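# Spin Transport in Gapped Quantum Chains: The Low-Temperature Kinetic Limit

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Sachdev–Damle law for the spin correlations of a gapped quantum chain at low temperature: on the scale of the mean free path and the mean free time, the magnetization moves like that of a classical gas of impenetrable points. We cover all finite-range chains that satisfy three conditions at zero temperature. We verify these conditions for the Heisenberg ladder with strong rungs and for a class of weakly coupled chains.

## 1. Introduction and statement of the results

Deriving the transport of a conserved quantity from the unitary dynamics of an interacting lattice system is a basic problem of quantum statistical mechanics. For antiferromagnetic chains with a spectral gap there is a precise prediction, due to Sachdev and Damle [SD, DS], who built on [SY]. At low temperature the chain carries a very dilute gas of slow magnons. Two slow particles on a line bounce off each other, so the spins should keep their order and be carried along as labels by the hard-point gas of Jepsen [Je] and Harris [Har]. This gives a universal crossover from ballistic to diffusive motion, with an explicit diffusion constant.

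Sachdev and Damle asserted that their formulas become exact as the temperature tends to zero, and noted that a proof was missing. The subject has been debated since. Ballistic transport was proposed in [Fu], and superdiffusion at fixed temperature in [DMKI]; see the reviews [Be, BGI]. The prediction has been tested numerically and, in integrable models, by form-factor expansions [AKT] and generalized hydrodynamics [DMKI]. We know of no earlier proof for a non-integrable chain. Rigorous low-density limits such as [Du] concern a small system in an ideal gas. Here the particles collide with one another, their number is not conserved, and the time between collisions is exponentially large in the inverse temperature.

We do not use integrability. We use the KMS condition to bound errors by imaginary-time evolutions, uniformly in the observable against which they are tested; uniform bounds of this kind appear in the work of Lenci and Rey-Bellet on large deviations [LR]. The uniformity lets us add the errors over a mean free time. We also borrow the energy-decreasing almost local operators of algebraic scattering theory [BPS, BDN], the energy filters of [Ki], and Matsui's split property [Ma].

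As an example, take the two-leg spin-½ Heisenberg ladder

$$H=\sum_x \mathbf S_x\cdot\mathbf S'_x+\lambda\sum_x\big(\mathbf S_x\cdot\mathbf S_{x+1}+\mathbf S'_x\cdot\mathbf S'_{x+1}\big),\tag{1.1}$$

where $\lambda>0$ is small but fixed. Let $s_x=S^3_x+S'^3_x$, let $\tau_t$ be the dynamics, and let $\omega_\beta$ be the equilibrium state of the infinite ladder. The lowest excitations form $M=3$ bands with a common dispersion relation $\varepsilon(k)$, whose minimum $\Delta$ is attained at $k_0=\pi$. The density, thermal velocity and mean free time of these particles are

$$\rho=\frac{M e^{-\beta\Delta}}{\sqrt{2\pi\beta\,\varepsilon''(k_0)}},\qquad v_\beta=\sqrt{\frac{\varepsilon''(k_0)}{\beta}},\qquad t_\beta=\frac1{\rho v_\beta}.\tag{1.2}$$

**Crossover function.** For $f,g\in C_c^\infty(\mathbb R)$ and every $t>0$ we prove that

$$\lim_{\beta\to\infty}\sum_{x,y}f(\rho x)g(\rho y)\,\omega_\beta\big(\tau_{t t_\beta}(s_x)\,s_y\big)=\frac23\int g(y)\,\mathbb E f(y+\xi_t)\,dy ,\tag{1.3}$$

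where $\xi_t$ is the displacement of a tagged particle in the hard-point gas. Its law is

$$\mathbb P(\xi_t\le x)=\mathbb P\big(N_+-N_-+1_{\{vt\le x\}}\ge1\big).\tag{1.4}$$

Here $v$ is a standard Gaussian, $N_\pm$ are Poisson variables with means $\mathbb E(x-vt)_\pm$, and the three variables are independent. Up to the choice of time unit, the density of $\xi_t$ is the scaling function $F_2$ of [SD]. We also obtain the joint characteristic functions of the magnetization at any number of times.

**Diffusion.** For large $t$ the right side of (1.3) is governed by a heat kernel. In lattice units the diffusion constant is

$$D_s=\varepsilon''(k_0)\,e^{\beta\Delta}/M .\tag{1.5}$$

With $\varepsilon''=c^2/\Delta$ this is the predicted value $c^2e^{\Delta/T}/3\Delta$. The limit $\beta\to\infty$ is taken first. We make no claim about infinite times at fixed temperature, which is the regime of [DMKI].

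**Other chains.** The general theorem needs no small coupling. It assumes a unique gapped translation-invariant ground state, a nondegenerate band minimum, and no resonance at the two-particle threshold. For the spin-1 Heisenberg chain the first assumption has recently been proved [OA, Ta]. We have not verified the other two for that model. Throughout we work in zero magnetic field.

Section 2 fixes the framework. The general statements and their proofs are in Section 3.

## 2. Quantum spin chains

### 2.1 Observable algebras

Let $\mathcal A$ be the quasi-local algebra of a chain of finite-dimensional spins, with local algebras $\mathcal A_\Lambda$. We write $A_x$ for the translate of $A$ by $x\in\mathbb Z$. A local self-adjoint $h$ defines the dynamics $\tau_t$, with generator $\delta=i\sum_x[h_x,\cdot\,]$. The conserved spin is a self-adjoint $s\in\mathcal A_{\{0\}}$ with $\sum_x[s_x,h]=0$.

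The almost local observables form the Fréchet algebra $\mathcal A_\infty$ defined by the norms

$$\|A\|_p=\|A\|+\sup_{n\ge1}n^p\operatorname{dist}(A,\mathcal A_{[-n,n]}),\qquad p\in\mathbb N;$$

see [BDN, KS]. To *truncate* an observable means to take a normalized partial trace. This preserves positivity and realizes the distance up to a factor 2. We have $\|A\|_p^2\le C\|A\|\|A\|_{2p}$, and $[A,B_x]=O(|x|^{-\infty})$ in every norm. The derivation $\delta$ is continuous on $\mathcal A_\infty$, and the Lieb–Robinson bound gives

$$\|\tau_t(A_x)\|_p\le C_p(1+|t|+|x|)^p\|A\|_p .\tag{2.1}$$

A sum $\sum_jA_jB_j$ is *regular* if $\sum_j\|A_j\|_p\|B_j\|_p<\infty$ for all $p$. Suppose that the two factors range over given closed subspaces. The regular sums then form a quotient of a completed projective tensor product. They are therefore a Fréchet space, which contains the absolutely convergent integrals of such products. Each regular sum can be written as $\sum_j\lambda_jA_jB_j$, with summable $\lambda_j\geq0$ and with $A_j,B_j$ bounded in every norm ([Tr], Theorem 45.1).

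### 2.2 Energy and momentum transfer

The Arveson spectrum $\operatorname{Sp}A\subset\mathbb R\times\mathbb T$ is the set of $(E,K)$ for which $e^{itE-ixK}$ occurs in the Fourier decomposition of $\tau_t(A_x)$. One has $\operatorname{Sp}A^*=-\operatorname{Sp}A$ and $\operatorname{Sp}AB\subset\overline{\operatorname{Sp}A+\operatorname{Sp}B}$. In a covariant representation, $A$ shifts energy and momentum by $\operatorname{Sp}A$.

If $\varphi(E,K)$ is bounded together with all its derivatives, the *filter* $\varphi\cdot A$ multiplies the Fourier components by $\varphi$. It is the integral of the space-time translates of $(1-\delta^2)A$ against the Fourier transform of $\varphi/(1+E^2)$. Hence, for a suitable $p'$,

$$\|\varphi\cdot A\|_p\le C_p\|\varphi\|_{C^{p+3}}\|A\|_{p'}.\tag{2.2}$$

We say that $d\in\mathcal A_\infty$ *lowers the energy by* $E_0$ if $\operatorname{Sp}d^*\subset\{E\ge E_0\}$. If this holds for some $E_0>0$, we call $d$ an *annihilator*. A state $\varrho$ is a ground state if and only if $\varrho(d^*d)=0$ for all annihilators ([BR], Proposition 5.3.19).

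### 2.3 KMS states

There is a unique KMS state $\omega_\beta$ at each $\beta$ [Ar]; in particular it is translation invariant. Let $\Omega_\beta$ be its GNS vector. We measure errors in the norm

$$\|Y\|_*=\sup_{\|Z\|\le1}|\omega_\beta(ZY)| ,$$

which is invariant under the dynamics.

Let $d$ lower the energy by $E_0$, and set $\tilde d=\tau_{-i\beta}(d)$. This is the filter of $d$ by $e^{\beta E}$, cut off at $E=-E_0+1/\beta$. By (2.2) and the KMS condition,

$$\|\tilde d\|_p\le C_p\beta^{p+3}e^{-\beta E_0}\|d\|_{p'},\qquad \omega_\beta(Zd)=\omega_\beta(\tilde dZ).\tag{2.3}$$

Consequently

$$\|Yd\|_*\le\|Y\Omega_\beta\|\,\|\tilde d\| .\tag{2.4}$$

We also need Hölder's inequality. If $n$ is even and $A_1,\dots,A_n$ have bounded energy transfer, then

$$|\omega_\beta(A_1\cdots A_n)|^n\le\prod_{j=1}^n\ \sup\big|\omega_\beta\big(\tau_{i\beta t_1}(A_j^\#)\cdots\tau_{i\beta t_n}(A_j^\#)\big)\big|.\tag{2.5}$$

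The supremum is over $|t_l|\le2$ and over the choice $A_j^\#\in\{A_j,A_j^*\}$ in each factor. Indeed, in Haagerup's $L^p$ spaces [Haa], with $\mathsf D$ the density of $\omega_\beta$, the expectation equals $\operatorname{tr}\prod_j\tau_{i\beta(n-j+1)/n}(A_j)\mathsf D^{1/n}$. The $n$-th power of the $L^n$ norm of each factor is one of the expectations on the right.

### 2.4 The hard-point gas

Let $(x_i)$ be a Poisson process of unit intensity on $\mathbb R$, in increasing order. Give the points independent standard Gaussian velocities $v_i$ and independent uniform labels $m_i\in\{1,\dots,M\}$. The particles move freely, and when two of them meet they exchange velocities and keep their labels. Thus the unlabelled configuration streams freely, while the order of the labels is frozen.

Almost surely, only finitely many free lines meet a bounded space-time region, so the flow is well defined [Har]. It preserves the probability measure. We denote by $U(t)$ its unitary group on $L^2$ and by $\mathcal L$ the generator. Given numbers $\sigma_1,\dots,\sigma_M$, the classical magnetization is

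$$\Sigma_t(f)=\sum_i\sigma_{m_i}f(x_i(t)).$$

## 3. The kinetic limit

Our three assumptions concern the chain at zero temperature.

**H1: Gap.** There is exactly one translation-invariant ground state $\omega$. In its GNS representation $(\mathcal H,\Omega)$ the Hamiltonian $H$ has kernel $\mathbb C\Omega$, and $\Delta=\inf(\operatorname{spec}H\setminus\{0\})>0$.

The representation is then irreducible, and it is faithful because $\mathcal A$ is simple. We write $e^{-iKx}$ for the translations and define the total spin by $QA\Omega=\sum_x[s_x,A]\Omega$. Adding a constant to $s$, we arrange that $\omega(s)=0$.

**H2: Particles.** For some $\eta_0\in(0,\Delta/2)$, the spectral subspace $0<H<\Delta+\eta_0$ is $L^2(I,dk/2\pi)\otimes\mathbb C^M$, where $I$ is an open arc. On this subspace $K=k$, $H=\varepsilon(k)$ and $Q=\operatorname{diag}(\sigma_1,\dots,\sigma_M)$. The function $\varepsilon$ is smooth on $\bar I$, satisfies $\varepsilon''>0$, and attains its minimum $\Delta$ at $k_0\in I$.

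**H3: No threshold resonance.** The point $(2\Delta,2k_0)$ has a neighborhood $\mathcal U$ with the following property. If $P_\eta$ is the spectral projection of $(H,K)$ onto $\mathcal U\cap\{E\le2\Delta+\eta\}$, then

$$\|P_\eta B\Omega\|^2=o(\eta^{3/2})\quad\text{as }\eta\downarrow0,\qquad B\in\mathcal A_\infty.\tag{3.1}$$

**Remark 3.1.** Condition H3 takes the place of the assumption in [SD] that slow particles are totally reflected. If two-particle form factors vanish linearly in the relative momentum, the left side of (3.1) is of order $\eta^2$. At a resonance it is of order $\eta$. Some such condition is necessary. Two uncoupled XX chains in a strong field, with $s$ the difference of their magnetizations, satisfy H1 and H2 but transport $s$ ballistically.

With the scales (1.2), define

$$S_t(f)=\sum_xf(\rho x)\,\tau_{tt_\beta}(s_x).$$

**Theorem 3.2.** *Assume H1–H3. For all real $f_1,\dots,f_n\in C_c^\infty(\mathbb R)$ and all $t_1,\dots,t_n\in\mathbb R$,*

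$$\lim_{\beta\to\infty}\omega_\beta\big(e^{iS_{t_1}(f_1)}\cdots e^{iS_{t_n}(f_n)}\big)=\mathbb E\exp\Big(i\sum_j\Sigma_{t_j}(f_j)\Big),\tag{3.2}$$

$$\lim_{\beta\to\infty}\omega_\beta\big(S_{t_1}(f_1)S_{t_2}(f_2)\big)=\mathbb E\big[\Sigma_{t_1}(f_1)\Sigma_{t_2}(f_2)\big].\tag{3.3}$$

The assumptions can be checked at weak coupling. Let the one-site space be $\mathbb C|0\rangle\oplus\mathbb C^M$ with $M\ge2$, and let $\mathsf n$ project onto $\mathbb C^M$. Take $h=\mathsf n+\lambda h'$ with $h'\in\mathcal A_{\{0,1\}}$. Suppose that $h'$ is invariant under a group of one-site unitaries that fixes $|0\rangle$, is irreducible on $\mathbb C^M$, and contains the rotations generated by $s$. By Schur's lemma the following quantities do not depend on $m$:

$$\mathsf t=\langle0m|h'|m0\rangle,\qquad \mathsf V=h'_{\rm pair}-\langle m0|h'|m0\rangle-\langle0m|h'|0m\rangle+\langle00|h'|00\rangle .$$

Here $h'_{\rm pair}$ is the compression of $h'$ to $\mathbb C^M\otimes\mathbb C^M$.

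**Theorem 3.3.** *Conditions H1–H3 hold for all sufficiently small $\lambda>0$ in each of the following cases.*

1. *$\mathsf t\ne0$, and $-2|\mathsf t|$ is not an eigenvalue of $\mathsf V$.*
2. *The chain is the Heisenberg ladder (1.1).*

**Remark 3.4.** Case 1 includes the spin-1 Heisenberg chain with large single-ion anisotropy, where $\mathsf t=1$ and $\operatorname{spec}\mathsf V=\{\pm1\}$. It also includes the chain of antiferromagnetic dimers joined by weak ferromagnetic bonds, where $|\mathsf t|=\frac14$ and $\operatorname{spec}\mathsf V=\{\pm\frac14,\frac12\}$.

**Corollary 3.5.** *Assume H1–H3 and $\sum_m\sigma_m=0$. Then (1.3) holds with $2/3$ replaced by $M^{-1}\sum_m\sigma_m^2$. As $t\to\infty$, $\xi_t/\sqrt t$ converges in law to a centered Gaussian of variance $\sqrt{2/\pi}$, which corresponds to (1.5).*

*Proof.* The spins of the classical particles are centered, mutually independent, and independent of the trajectories. So only the diagonal terms contribute to the right side of (3.3), and the Palm formula gives (1.3).

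Put the tagged particle at the origin, with velocity $v$. Let $N_+$ count the other free lines that start to the right of $0$ and end to the left of $x$, and let $N_-$ count the opposite crossings. Conservation of order gives (1.4). The variable $N_+-N_-$ has mean $x$ and variance $\mathbb E|x-vt|$. For $x=O(\sqrt t)$ this variance is asymptotic to $t\sqrt{2/\pi}$, and the central limit theorem applies, as in [Har, Je]. Finally, $2D_s=\sqrt{2/\pi}\,\rho^{-2}t_\beta^{-1}$ is (1.5). ∎

The proof of Theorem 3.2 has four steps. We show that every almost local observable that kills $\Omega$ is built from annihilators. We deduce that $\omega_\beta$ describes a Poisson gas at equal times. We then estimate the collisions in the norm $\|\cdot\|_*$. Finally, we show that the resulting equations of motion determine the hard-point flow.

### 3.1 Observables that annihilate the ground state

Let $|\cdot|$ denote the distance to $0$ on $\mathbb T$, and set

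$$\Gamma_n(\kappa)=\{(E,K):E\ge n\Delta-\kappa+c_0|K-nk_0|^2/n\}.$$

By H2 we can fix $c_0>0$ so that $\Gamma_1(0)$ contains both $\{E\ge3\Delta/2\}$ and the joint spectrum of $(H,K)$ on $\Omega^\perp$. By the Cauchy–Schwarz inequality, $\Gamma_n(\kappa)+\Gamma_{n'}(\kappa')\subset\Gamma_{n+n'}(\kappa+\kappa')$.

We use three left ideals of $\mathcal A_\infty$:

- $\mathcal N=\{B\in\mathcal A_\infty:B\Omega=0\}$.
- $\mathcal J_0$ consists of the finite sums $\sum Z_jd_j$ with annihilators $d_j$.
- For a closed set $S$, $\mathcal J(S)$ is the Fréchet space of regular sums $\sum Z_jd_j$ with $\operatorname{Sp}d_j^*\subset S$.

**Theorem 3.6.** *For $0<\kappa\le\Delta/2$ we have $\mathcal N=\mathcal J(\Gamma_1(\kappa))$, with equal topologies.*

The equality of the topologies follows from that of the sets, by the open mapping theorem. We need three lemmas.

**Lemma 3.7.** *Let $B\in\mathcal J(S)$ with $\operatorname{Sp}B\subset S'$, and let $\zeta>0$. In the representation $B=\sum Z_jd_j$ one can take $\operatorname{Sp}Z_j$ within distance $\zeta$ of $S+S'$.*

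*Proof.* Use a filter to split $Z_j=Z_j'+Z_j''$, where $Z'_j$ has the required spectrum and $\operatorname{Sp}Z_j''$ is at distance at least $\zeta/2$ from $S+S'$. Let $\varphi$ equal 1 near $S'$ and vanish at distances above $\zeta/4$ from it. Then $\varphi\cdot(Z_j''d_j)=0$, so $B=\sum_j\varphi\cdot(Z_j'd_j)$. This is an absolutely convergent integral of products of the required kind. ∎

**Lemma 3.8.** *There are positive operators $u\in\mathcal N$ and $D_{xy}\in\overline{\mathcal J_0}$, for $x<y$, with the following properties. The closure is taken in $\mathcal A_\infty$.*

1. *If $B\in\mathcal A_{[x+r,y-r]}$ and $\|B\|\le1$, then $B^*B\le C(\|B\Omega\|^2+u_x+u_y+D_{xy}+r^{-1})$.*
2. *$D_{xy}\le C(y-x)\sum_{z=x}^yu_z$.*
3. *$\|D_{xy}\|\le C$ and $\operatorname{dist}(D_{xy},\mathcal A_{[x-r,y+r]})=O(r^{-\infty})$, uniformly in $x,y$.*

*Proof.* A pure gapped ground state of a finite-range translation-invariant chain is split ([Ma], Corollary 3.2). That is, $\mathcal H=\mathcal H_L\otimes\mathcal H_R$, with the half-lines $(-\infty,0]$ and $[1,\infty)$ acting on the two factors.

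Consider two copies of the chain, with Hamiltonian $H^{(2)}$ and ground state $\Omega^{(2)}=\Omega\otimes\Omega$. Let $\mathsf F$ exchange the two copies of $\mathcal H_R$. By irreducibility, $\mathsf F_x\mathsf F_y$ is a multiple of the local unitary that exchanges the copies on $(x,y]$. Conjugation by $\mathsf F$ preserves every local algebra and changes the doubled interaction only at the cut. Hence $\mathsf FH^{(2)}\mathsf F-H^{(2)}$ is local. By the Lieb–Robinson bound, the cocycle $\tau_t(\mathsf F)\mathsf F$ is almost local, with norms growing polynomially in $t$.

Choose a local $A$ with $\langle\Omega^{(2)},A\mathsf F\Omega^{(2)}\rangle=1$. Filter $A\mathsf F$ by a real even function of $E$ that is supported in $(-\Delta/4,\Delta/4)$ and equals 1 at 0. Let $W$ be the self-adjoint part of the result. Then

$$W\Omega^{(2)}=\Omega^{(2)},\qquad W=V\mathsf F=\mathsf FV',$$

with $V,V'$ almost local. The operators $w=1-W^2$ and $w'=\mathsf F(W_1-W)$ are almost local and kill $\Omega^{(2)}$. Put $W_{xy}=W_xW_y=V_x\mathsf F_x\mathsf F_yV_y'$ and $\mathcal E=\mathrm{id}\otimes\omega$, and define

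$$u=\mathcal E(w^2+w'^*w'),\qquad D_{xy}=\mathcal E(W_{xy}^*W_{xy})-\mathcal E(W_{xy})^*\mathcal E(W_{xy}).$$

Item 3 is clear from these formulas. Since $u\geq0$ and $\omega(u)=0$, we have $u\in\mathcal N$.

For a unit vector $\psi$, set $\Psi=\psi\otimes\Omega$. If $P^\perp$ projects onto $\Omega^\perp$, then

$$\langle\psi,D_{xy}\psi\rangle=\|(1\otimes P^\perp)W_{xy}\Psi\|^2\le\|(W_{xy}-1)\Psi\|^2 .$$

Item 2 follows, because $W_{xy}-1=-w_x+\sum_{z=x}^{y-1}W_x\mathsf F_zw_z'$.

For item 1 we use two identities, valid up to $O(r^{-\infty})$:

$$1-W_{xy}^*W_{xy}=w_y+W_y^2w_x,\qquad (B\otimes1)W_{xy}^*=W_{xy}^*(1\otimes B).$$

They give

$$\|B\psi\|\le C\big(\|(1\otimes B)W_{xy}\Psi\|+\|w_x\Psi\|+\|w_y\Psi\|\big)+O(r^{-\infty}).$$

The first norm on the right is at most $C\|B\Omega\|+\langle\psi,D_{xy}\psi\rangle^{1/2}$, which proves item 1.

Finally, let $(\psi_j)$ be an orthonormal basis of $\Omega^\perp$, and let $d_j=(\mathrm{id}\otimes\langle\psi_j,\cdot\,\Omega\rangle)(W_{xy})$. The operator $W_{xy}$ changes the total energy by at most $\Delta/2$, while the second copy gains at least $\Delta$. So $d_j$ is an annihilator. The partial sums of $\sum_jd_j^*d_j$ are bounded in every $\|\cdot\|_p$ and converge in norm to $D_{xy}$; both facts follow by truncating $W_{xy}$. They therefore converge in $\mathcal A_\infty$. ∎

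**Lemma 3.9.** *For $n\ge n_0$, let $Y_n\in\mathcal N$ be positive, with $\|Y_n\|\le n^C$. Assume that $Y_n$ is within $n^CO(r^{-\infty})$ of $\mathcal A_{[-n^2-n-r,\,n^2+n+r]}$. Assume also that*

$$B^*B\le\tfrac18+C\|B\Omega\|^2+Y_n\quad\text{for all }B\in\mathcal A_{[-n^2,n^2]}\text{ with }\|B\|\le1.$$

*Then every $B\in\mathcal N$ equals $\sum_nZ_nY_n$, with $\|Z_n\|_p=O(n^{-\infty})$ for all $p$.*

*Proof.* Put $G_n=(1+8Y_n)^{-1}$. Since $G_nY_nG_n\le1/32$, the assumption gives $\|BG_n\|\le\frac12\|B\|+C\|B\Omega\|$ on $\mathcal A_{[-n^2,n^2]}$.

Given $B\in\mathcal N$, let $B_{n_0}=B$ and $B_{n+1}=B_nG_n$. All the $B_n$ kill $\Omega$. Truncate the $Y_m$ and use the resolvent identity. This shows that each norm $\|B_n\|_p$ grows at most polynomially, and that $B_n$ is within $O(n^{-\infty})$ of $\mathcal A_{[-n^2,n^2]}$. Hence $\|B_{n+1}\|\le\frac12\|B_n\|+O(n^{-\infty})$, and so $\|B_n\|=O(n^{-\infty})$. By interpolation the same holds for $\|B_n\|_p$. Thus $B=\sum_n(B_n-B_{n+1})=\sum_n8B_{n+1}Y_n$. ∎

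*Proof of Theorem 3.6.* By Lemma 3.8, we may apply Lemma 3.9 with $Y_n=Cn^2\sum_{|z|\le n^2+n}u_z$. So the map

$$(Z^z)_{z\in\mathbb Z}\longmapsto\sum_zZ^zu_z,\tag{3.4}$$

defined on rapidly decreasing sequences in $\mathcal A_\infty$, is onto $\mathcal N$. It is therefore open.

We claim next that for each $\zeta>0$ there are an integer $L$ and a finite sum $D=\sum d_i^*d_i$, with annihilators $d_i$, such that

$$L^{-1}\sum_{z=1}^Lu_z\le\zeta+D.$$

Suppose not. Take a norm-dense sequence $(d_i)$ of annihilators. For each $L$, choose a state that violates the inequality with $D=\sum_{i,z=1}^L(d_i^*d_i)_z$, and average it over $L$ translations. A limit point of these averages is translation invariant, vanishes on every $d_i^*d_i$, and is at least $\zeta$ on $u$. It is a ground state different from $\omega$, contrary to H1.

Now average item 1 of Lemma 3.8 over $L$ consecutive values of $y=-x$ in $[n^2+n/2,n^2+n]$, and use the claim with small $\zeta$. We obtain operators $Y_n\in\overline{\mathcal J_0}$ that satisfy Lemma 3.9. Thus $\mathcal J_0$ is dense in $\mathcal N$.

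Since (3.4) is open, we can write

$$u=D'+\sum_zZ^zu_z,\qquad D'\in\mathcal J_0,\qquad\sum_z\|Z^z\|\le\tfrac12 .$$

Substitute this identity into itself repeatedly. The coefficients of order $n$ are $O(n^{C_p}2^{-n})$ in every weighted norm $\sum_z(1+|z|)^p\|\cdot\|_p$. Indeed, in a product of $n$ factors only one needs the norm $\|\cdot\|_p$, and the weight can be put on the longest step. The series therefore converges and expresses $u$ through translates of $D'$. As $D'$ is a finite sum, we conclude that $\mathcal N=\mathcal J(\{E\ge\gamma\})$ for some $\gamma>0$.

It remains to improve $\gamma$. We may assume $\kappa\le\Delta/7$. Let $d$ lower the energy by $\gamma$. Split it by a filter as $d=d'+d''$, with $\operatorname{Sp}d'^*\subset\Gamma_1(\kappa)$ and $\operatorname{Sp}d''^*$ disjoint from $\Gamma_1(0)$. Then $d''^*\in\mathcal N$. By Lemma 3.7, $d''^*=\sum Z_jd_j$, where $Z_j^*$ lowers the energy by $7\gamma/4$. Taking adjoints, we get $d''\in\mathcal J(\{E\ge7\gamma/4\})$. The dependence on $d$ is continuous by the closed graph theorem. Hence

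$$\mathcal N=\mathcal J\big(\Gamma_1(\kappa)\cup\{E\ge7\gamma/4\}\big).$$

Finitely many repetitions give $\gamma=\Delta-\kappa$. One more proves the theorem, since $\frac74(\Delta-\kappa)\ge\frac32\Delta$. ∎

**Corollary 3.10.**

1. *Every $B\in\mathcal A_\infty$ equals $\omega(B)+B'+B''^*$, where $B',B''\in\mathcal N$ are obtained by fixed filters. For some $p_0$,*
$$\|B'\Omega_\beta\|+\|B''\Omega_\beta\|\le Ce^{-\beta\Delta/5}\|B\|_{p_0}.$$
*Moreover, $\omega(AB_x)=\omega(A)\omega(B)+O(|x|^{-\infty})$.*
2. *For every small $\kappa>0$ there is a regular sum $\sum_jb_j^*d_j$, in which $b_j$ and $d_j$ lower the energy by $\Delta-\kappa$, such that*
$$H=\sum_{j,x}b_{j,x}^*d_{j,x}\quad\text{on }\mathcal A_\infty\Omega .\tag{3.5}$$

*Proof.* For item 1, let $B''^*=\varphi\cdot B$, where $\varphi=0$ for $E\le\Delta/4$ and $\varphi=1$ for $E\ge\Delta/2$. The bound follows from Theorem 3.6 with $\kappa=\Delta/2$, because (2.3) gives $\|d\Omega_\beta\|^2\le\|d\|\|\tilde d\|$. The truncated correlation equals $\omega([A,B''^*_x])$.

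For item 2, filter $h-\omega(h)$ by a function of $E$ with small support, equal to 1 at 0. The result $\bar h$ lies in $\mathcal N$, and $\sum_x[\bar h_x,\cdot\,]=\sum_x[h_x,\cdot\,]$, as in [Ki]. Apply Theorem 3.6 and Lemma 3.7 to $\bar h$. ∎

### 3.2 Particles and equal-time correlations

From now on $\kappa>0$ is a small parameter. Each statement involves products of a bounded number $N$ of observables, and holds when $\kappa$ is small enough in terms of $N$. We use the auxiliary scales

$$\theta=e^{\kappa\beta},\qquad\ell=\lceil\theta^4\rceil,\qquad R=\theta^5 .$$

We write $X\lessapprox Y$ if $X\le C_\kappa e^{C\kappa\beta}Y$. The constant $C$ in the exponent, and the constant $c>0$ in errors $O(\rho^c)$, do not depend on $\kappa$. A quantity is *negligible* if it is $O(\rho^\infty)$. In particular, almost local operators at a distance of at least $\theta$ commute up to negligible errors.

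An annihilator has *order* $n$ if $\operatorname{Sp}d^*\subset\Gamma_n(2n\kappa)$. Orders add under multiplication, and (2.3) gives $\|\tilde d\|_p\lessapprox\rho^n\|d\|_{p'}$.

**Lemma 3.11.** *After a $k$-dependent change of the basis $(e_m)$ of $\mathbb C^M$ that commutes with $Q$, there are $a_1,\dots,a_M\in\mathcal A_\infty$ with*

$$a_m^*\Omega=\chi(k)e_m,\qquad\operatorname{Sp}a_m^*\subset\Gamma_1(\kappa)\cap\{E\le\Delta+\kappa\}.$$

*Here $\chi\in C_c^\infty(I)$ is real and equals 1 near $k_0$.*

*Proof.* Let $(A\Omega)(k)\in\mathbb C^M$ denote the one-particle component of $A\Omega$. The inner product of two such components is smooth near $k_0$, with bounds in terms of the norms $\|\cdot\|_p$. Indeed, after an energy filter its Fourier coefficients are truncated correlations.

On one-particle states, (3.5) reads

$$\varepsilon(k)\mathbf 1=\sum_j|(b_j^*\Omega)(k)\rangle\langle(d_j^*\Omega)(k)| ,$$

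and the series converges uniformly near $k_0$. So finitely many of the vectors $(d_j^*\Omega)(k)$ form a frame there, with a uniform lower bound. Decompose the $d_j$ into components of definite spin. In each eigenspace of $Q$ we can then select a basis whose Gram matrix is invertible at $k_0$. Orthonormalize it with the inverse square root of this smooth matrix, and cut off in $k$ and $E$. These operations are filters. ∎

Extend $\varepsilon$ smoothly to $\mathbb T$, and write $\varepsilon(k)=\sum_y\varepsilon_ye^{-iky}$. We suppress the label $m$ when it plays no role. Define $r$ by

$$\delta(a^*)=i\sum_y\varepsilon_ya_y^*+r^*.\tag{3.6}$$

Then $r$ is an annihilator of order one, and $r^*\Omega=0$. Theorem 3.6 and Lemma 3.7 give a regular sum

$$r=\sum_jb_j^*d_j,\qquad b_j\text{ of order one},\quad d_j\text{ of order two}.\tag{3.7}$$

A *collision operator* is a regular sum $e=\sum_jb_j^*d_j$, independent of $\beta$, in which $b_j$ lowers the energy by $\Delta/2$ and $d_j$ has order two.

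Let $\nu_m=a_m^*a_m$. For a real smooth function $\phi(k)$, let $\nu^\phi=\sum_ma_m^*(\phi\cdot a_m^*)^*$. For $\nu=\nu_m$, equation (3.6) gives the continuity equation

$$\delta(\nu_x)=\mathsf j_x-\mathsf j_{x+1}+e_x,\qquad \mathsf j=-i\sum_y\varepsilon_y\sum_{0\le z<y}a_z^*a_{z-y},\qquad e=r^*a+a^*r .\tag{3.8}$$

For $y<0$ the inner sum means $-\sum_{y\le z<0}$. By (3.7), $e$ is a collision operator. In the same way, $\nu^\phi$ has a current $\mathsf j^\phi$ and a collision operator $e^\phi$.

A *density* is an operator $q\in\mathcal N$ with two properties. Its energy transfer lies in $[-2\kappa,2\kappa]$. On one-particle states with $\varepsilon(k)\le\Delta+\eta_0/2$, the sum $\sum_xq_x$ acts as multiplication by a bounded function $\mathsf s_q(k,m)$, which we call its *symbol*. The adjoint of a density is a density. The symbols of $\nu_m$ and $\nu^\phi$ are $\chi^21_{\{m\}}$ and $\chi^2\phi$. Passing to the current multiplies them by $\varepsilon'(k)$. The symbol of $\delta(\nu_m)$ is zero.

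For densities $q^1,\dots,q^n$, set

$$\hat N(F;q^1,\dots,q^n)=\sum_{x_{l+1}>x_l+R}F(\rho x_1,\dots,\rho x_n)\,q^1_{x_1}\cdots q^n_{x_n}.$$

The function $F$ may depend on $\beta$. We require it to be uniformly bounded, supported in a fixed cube, and uniformly Lipschitz off a bounded number of hyperplanes $\{x_l=\text{const}\}$.

The classical counterpart of $\hat N$ is

$$N=\sum_{i_1<\dots<i_n}F(x_{i_1},\dots,x_{i_n})\prod_l\mathsf s_{q^l}(k_{i_l},m_{i_l}).$$

Here $(x_i,k_i,m_i)$ is the Poisson process with intensity $\rho^{-1}e^{-\beta\varepsilon(k)}dx\,dk/2\pi$ on $\{\varepsilon\le\Delta+\eta_0/2\}$, for each label. We denote its expectation by $\mathbb E_\beta$. In the variable $v=\varepsilon'(k)/v_\beta$, its intensity converges, with all moments in $v$, to that of Section 2.4.

**Proposition 3.12.** *For any product of operators $\hat N_l$ of this form, and uniformly for bounded real $t_l$,*

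$$\omega_\beta\Big(\prod_l\tau_{i\beta t_l}(\hat N_l)\Big)=\mathbb E_\beta\prod_lN_l+O(\rho^c).$$

Adjoints are included, since $\hat N^*$ has the same form up to a negligible error.

*Proof.* The operator $\tau_{i\beta t}(q)$ is a filter of $q$. It has the same symbol, and a representation $\sum Z_jd_j$ with $d_j$ of order one and with norms $\lessapprox1$. We therefore omit the imaginary times from the notation.

Expand the product. In each term, link two sites if their distance is at most $R/N$. No cluster contains two sites of the same factor $\hat N_l$. The number of terms with $n$ clusters is $\lessapprox\rho^{-n}$. Up to a negligible error, such a term is $\omega_\beta(Y_1\cdots Y_n)$, where $Y_i$ is the ordered product of the densities in the $i$-th cluster.

Apply Theorem 3.6 to the last density of each cluster, and write $Y_i=\sum_jY_{ij}d_{ij}$. Move all the $d_{ij}$ to the right, use (2.3), and return each $\tilde d_{ij}$ to its cluster. The term becomes

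$$\omega_\beta(B_1\cdots B_n),\qquad B_i=\sum_j\tilde d_{ij}Y_{ij}.$$

After translation to the origin, $\|B_i\|_{p_0}\lessapprox\rho$. Decompose $B_i$ as in Corollary 3.10, and move $B_i'$ to the right and $B_i''^*$ to the left. This gives

$$\Big|\omega_\beta(B_1\cdots B_n)-\prod_i\omega(B_i)\Big|\lessapprox\rho^ne^{-\beta\Delta/5}.$$

These errors add up to $O(\rho^c)$.

Consider a cluster $q^1_{x_1}\cdots q^{k}_{x_{k}}q$, with $q=\sum Z_jd_j$ at the origin. Its factor is

$$\omega(B)=\sum_j\big\langle e^{-\beta H}d_j^*\Omega,\;q^1_{x_1}\cdots q^{k}_{x_{k}}Z_j\Omega\big\rangle .$$

This is $\lessapprox\rho$. It decreases rapidly with the diameter of the cluster, because densities kill $\Omega$.

Terms in which two clusters are within $3R$ of each other, or one cluster is within $R$ of a discontinuity, contribute $\lessapprox\rho$ in total. In the other terms we may evaluate the functions $F$ and the ordering constraints at one site of each cluster, at the same cost. We may then sum freely over $x_1,\dots,x_k$.

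Restrict $d_j^*\Omega$ to energies at most $\Delta+\eta_0/2$. The error is $\lessapprox\rho e^{-\beta\eta_0/2}$. On this subspace each $\sum_xq_x^l$ acts by its symbol, and $\sum_j|(Z_j\Omega)(k)\rangle\langle(d_j^*\Omega)(k)|$ is the symbol of $q$. The weight of the cluster is therefore the integral, against $e^{-\beta\varepsilon(k)}dk/2\pi$, of the product of its symbols, summed over $m$. Replace the remaining sums over positions by integrals. The sum over partitions into clusters is then the moment formula for the Poisson process. ∎

### 3.3 Collision estimates

A collision occurs in the presence of distant particles, which we describe as follows. Fix $F\in C_c^\infty(\mathbb R^{1+n})$ and $0\le i\le n$. Let $F_x(y)=F(\rho x,y)$ if $y_1,\dots,y_i<\rho(x-R)$ and $y_{i+1},\dots,y_n>\rho(x+R)$, and let $F_x(y)=0$ otherwise. We call

$$X_x=\hat N(F_x;\nu_{m_1},\dots,\nu_{m_n})$$

a family of *spectators*. For $n=0$ it is the number $F(\rho x)$. Up to negligible errors, $X_x$ commutes with $\mathcal A_{[x-R/2,x+R/2]}$. Proposition 3.12 gives

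$$\|X_x^*X_x\Omega_\beta\|\le C,\qquad\|(X_{x+1}-X_x)\Omega_\beta\|+\|\delta(X_x)\Omega_\beta\|=O(\rho^c).\tag{3.9}$$

**Proposition 3.13.** *For every collision operator $e$ and every family of spectators, uniformly for bounded $t$,*

$$\Big\|\int_0^{tt_\beta}\tau_u\Big(\sum_xX_xe_x\Big)du\Big\|_*\longrightarrow0 .\tag{3.10}$$

*If $e=e^\phi$, the left side is $O(\beta^{-\infty})$.*

The first statement expresses reflection. The second expresses that two colliding particles keep their set of momenta.

*Proof.* We begin with two consequences of H3. By the uniform boundedness principle,

$$\|P_\eta B\Omega\|\le C\eta^{3/4}\|B\|_p\tag{3.11}$$

for some $p$ and all $\eta>0$. Next, take $\mathcal U$ to be a rectangle. For small $\kappa$ and $\eta_1$, it contains $\Gamma_2(4\kappa)\cap\{E\le2\Delta+2\eta_1\}$. Since $P_0=0$, the vector $d^*\Omega$ has energy at least $2\Delta$ whenever $d$ has order two.

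By clustering, $K$ has absolutely continuous spectrum on $\Omega^\perp$, so $\Omega^\perp=\int^\oplus\mathcal H_K\,dK/2\pi$. For a field of operators, define the trace norm per site

$$|||T|||=\int\|T(K)\|_{\rm tr}\,\frac{dK}{2\pi}.$$

The sum of all translates of $|\psi\rangle\langle\psi'|$ is the field $\mathsf R(\psi,\psi')$ with fibers $|\psi(K)\rangle\langle\psi'(K)|$. Its norm is at most $\|\psi\|\|\psi'\|$. With $e=\sum b_j^*d_j$ we associate

$$\mathsf C=\sum_j\mathsf R(b_j^*\Omega,d_j^*\Omega).$$

Let $\mu$ be a Schwartz probability density whose Fourier transform is supported in $[-1,1]$. A bar denotes the time average with weight $\mu(t/\theta)/\theta$. In Steps 1–3 we show that the left side of (3.10) is at most

$$C\beta^{3/2}\,\big|\big|\big|\overline{\mathsf C}\,e^{-\beta(H-2\Delta)}\big|\big|\big|+O(\beta^{-\infty}).\tag{3.12}$$

*Step 1: freezing the spectators.* By (2.4) and (3.9), $\|X_xe_x\|_*\lessapprox\rho^2$, and $O(1/\rho)$ sites contribute. Replacing the integrand in (3.10) by its time average produces only boundary terms, which are $\lessapprox\rho$. Times beyond $\theta^2$ contribute negligibly to the average.

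Divide the lattice into blocks $\Lambda$ of length $\ell$. In each block, replace $\tau_t(X_x)$ by a single spectator $X$. By (2.4) and (3.9), the cost per site is $\lessapprox\rho^{2+c}$. This remains $O(\rho^{c/2})$ after multiplication by $t_\beta/\rho$. We are left with $\|X\sum_{x\in\Lambda}\bar e_x\|_*$.

*Step 2: passing to the ground state.* Write $\bar e=\int b_\alpha^*d_\alpha\,d\alpha$, where $\alpha=(j,t)$ carries the weight $\lambda_j\mu(t/\theta)dt/\theta$, with $\lambda_j$ as in Section 2.1. By (2.3),

$$\Big\|X\sum_{x\in\Lambda}\bar e_x\Big\|_*\le\Big\|\sum_{x\in\Lambda}\int|Xb_{\alpha,x}^*\Omega_\beta\rangle\langle\tilde d_{\alpha,x}^{\,*}\Omega_\beta|\,d\alpha\Big\|_{\rm tr}.$$

With negligible error, truncate $b_{\alpha,x}$ and $\tilde d_{\alpha,x}$ to the concentric interval $\Lambda'$ of length $3\ell$, and move $X$ next to $\Omega_\beta$.

The trace norm depends only on the Gram kernels of the two families of vectors. Hence it depends only on the functionals that $X\Omega_\beta$ and $\Omega_\beta$ induce on $\mathcal A_{\Lambda'}$. By Corollary 3.10 and (3.9), these are within $O(\rho^c)$ in norm of $\|X\Omega_\beta\|^2\omega$ and $\omega$. Represent the functionals by the square roots of their density matrices, and use the Powers–Størmer inequality [PS]

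$$\|A^{1/2}-B^{1/2}\|_{\rm HS}^2\le\|A-B\|_{\rm tr}.$$

Up to $O(\rho^{2+c})$, our bound becomes

$$Ce^{-2\beta\Delta}\Big\|\sum_{x\in\Lambda}\int|e^{-iKx}\psi_\alpha\rangle\langle e^{-iKx}\psi'_\alpha|\,d\alpha\Big\|_{\rm tr},\tag{3.13}$$

where $\psi_\alpha=b_\alpha^*\Omega$ and $\psi_\alpha'=e^{-\beta(H-2\Delta)}d_\alpha^*\Omega$.

*Step 3: from a block to the whole lattice.* Both $\psi_\alpha$ and $\psi_\alpha'$ have the form $A_\alpha^*\Omega$, with an annihilator $A_\alpha$ such that

$$\|A_\alpha\|\le C\beta^3,\qquad\|A_\alpha\|_3\le C\beta^6(1+|t|)^3.$$

For $\psi'_\alpha$ this holds because $d_\alpha^*\Omega$ has no energy below $2\Delta$.

Let $G_y$ be the operator on $L^2(d\alpha)$ with kernel $\langle\psi_\alpha,e^{-iKy}\psi_{\alpha'}\rangle$, and define $G_y'$ likewise. Truncate the two annihilators at distance $|y|/2$, commute them, and use $A_\alpha\Omega=0$. The kernel becomes a sum of three inner products, each containing a truncation error. A kernel given by the inner products of two families of vectors has trace norm at most the product of their $L^2(d\alpha)$ norms. Therefore

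$$\|G_y\|_{\rm tr}\le\beta^C\min(1,\theta^3|y|^{-3}),\qquad\sum_y|y|\,\|G_y\|_{\rm tr}\le\beta^C\theta^2 ,$$

and the same holds for $G'_y$.

The trace norm in (3.13) equals $\|\mathsf G^{1/2}\mathsf G'^{1/2}\|_{\rm tr}$, where $\mathsf G=(G_{x'-x})_{x,x'\in\Lambda}$ and $\mathsf G'$ is defined likewise. Replace $\mathsf G$ by the matrix with entries $\sum_ne^{in\vartheta}G_{x'-x+n\ell}$, and do the same for $\mathsf G'$. Each matrix changes by at most $\beta^C\theta^2$ in trace norm. By Powers–Størmer, the trace norm in (3.13) changes by at most $\beta^C\theta\sqrt\ell$.

After a discrete Fourier transform, the new matrices are direct sums, over $K\ell=\vartheta$ mod $2\pi$, of the Gram operators of $\psi_\alpha(K)$ and $\psi'_\alpha(K)$. Averaging over $\vartheta$, we bound the trace norm in (3.13) by

$$\ell\,\big|\big|\big|\overline{\mathsf C}e^{-\beta(H-2\Delta)}\big|\big|\big|+\beta^C\ell/\theta .$$

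Since $t_\beta\rho^{-1}e^{-2\beta\Delta}=C\beta^{3/2}$, this proves (3.12).

*Step 4: reflection.* Split $d_j^*\Omega$ into the pieces $(P_{n/\beta}-P_{(n-1)/\beta})d_j^*\Omega$, for $1\le n\le\eta_1\beta$, and a remainder. The remainder makes an exponentially small contribution.

The time average connects only energies within $1/\theta\le1/\beta$ of each other, and $\mathsf R$ connects only equal momenta. In the $n$-th term we may thus replace $b_j^*\Omega$ by $P_{(n+1)/\beta}b_j^*\Omega$. The main part of (3.12) is then at most

$$C\sum_{j,n}e^{-n}\,\beta^{3/2}\,\|P_{(n+1)/\beta}b_j^*\Omega\|\,\|P_{n/\beta}d_j^*\Omega\| .$$

This tends to zero by (3.1), with (3.11) providing dominated convergence.

*Step 5: conservation of the momenta.* Let $e=e^\phi$, and let $\Phi=\sum_x\nu_x^\phi$ on $\mathcal A_\infty\Omega$. There is a smooth compactly supported function $G$ such that, for $k,k'$ near $k_0$,

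$$G\big(\varepsilon(k)+\varepsilon(k'),k+k'\big)=\phi(k)+\phi(k').\tag{3.14}$$

Indeed, by Whitney's theorem on even functions [Wh], both $\varepsilon(k)+\varepsilon(k')$ and the right side are smooth functions of $k+k'$ and $(k-k')^2$. Since $\varepsilon''(k_0)\ne0$, we can solve for $(k-k')^2$.

Choose $\eta>0$ so small that $\chi=1$ and (3.14) hold for all momenta with $\varepsilon\le\Delta+3\eta$. Let $g$ be smooth, supported in $|E-2\Delta|<\eta$, and equal to 1 near $2\Delta$. We claim that

$$\Xi=(\Phi-G(H,K))\,g(H)\quad\text{satisfies}\quad|||\Xi|||<\infty .$$

Let $g_1$ be smooth and supported in $|E-2\Delta|<2\eta$, with $Eg_1(E)=1$ on the support of $g$. Then $\Xi=\Xi Hg_1(H)$. Insert (3.5), with $\eta$ in place of $\kappa$, and call its annihilators $b'_j,d'_j$. The range of $d'_jg_1(H)$ has energy at most $\Delta+3\eta$. On that subspace, $|\Omega\rangle\langle\Omega|+\sum_{m,y}|a_{m,y}^*\Omega\rangle\langle a_{m,y}^*\Omega|$ is the identity. So, as forms on $\mathcal A_\infty\Omega$,

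$$\Xi=\sum_j\mathsf R\big(\Xi b_j'^*\Omega,\,g_1(H)d_j'^*\Omega\big)+\sum_{j,m,y}\mathsf R\big(\Xi b_j'^*a_{m,y}^*\Omega,\,g_1(H)d_j'^*a_{m,y}^*\Omega\big).$$

It suffices to show that $\|\Xi b^*a_y^*\Omega\|\le C\|b\|_p(1+|y|)^{-2}$ for annihilators $b$.

On $\mathcal A_\infty\Omega$, the operator $\Phi$ acts by a translation-invariant derivation, and $g(H)$ and $G(H,K)$ act by filters. Hence $\Xi b^*a_y^*\Omega=\sum_iA_iB_{i,y}\Omega$, with a regular sum that does not depend on $y$. The same sum satisfies

$$\sum_iA_i\Omega\otimes B_i\Omega=\big(\Phi\otimes1+1\otimes\Phi-G(H^{(2)},K^{(2)})\big)\,g(H^{(2)})\;b^*\Omega\otimes a^*\Omega .$$

The right side vanishes by (3.14), because $g(H^{(2)})$ forces both factors to have energy in $[\Delta,\Delta+\eta]$. By clustering, $\|\sum_iA_iB_{i,y}\Omega\|^2$ differs from the squared norm of the left side by $O(|y|^{-\infty})$. This proves the claim.

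An annihilator of order two maps the range of $g(H)$ into $\mathbb C\Omega$. So (3.8) gives

$$\mathsf Cg(H)=\sum_xe_xg(H)=i[H,\Phi]g(H)=i[H,\Xi].$$

Integrating by parts in the time average, we get $|||\overline{\mathsf C}g(H)|||\le C/\theta$. The field $\mathsf C$ vanishes below energy $2\Delta$, and the part $1-g(H)$ contributes an exponentially small amount to (3.12). Hence (3.12) is $O(\beta^{-\infty})$. ∎

### 3.4 Equations of motion

Let $\mathcal P$ be the unital algebra generated by the classical observables

$$A=\sum_if(x_i)v_i^n,\qquad O=\sum_{i_1<\dots<i_n}F(x_{i_1},\dots,x_{i_n})\prod_l1_{\{m_{i_l}=\mu_l\}},$$

where $f$ and $F$ are smooth and compactly supported, and $\mu_1,\dots,\mu_n$ are labels. Both are continuous through collisions. They lie in the domain of $\mathcal L$, which acts on them as $\sum_iv_i\partial_{x_i}$.

**Lemma 3.14.** *$\mathcal P$ is a core for $\mathcal L$.*

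*Proof.* Let $\bar{\mathcal P}$ consist of the functions $Y$ such that, for every $p<\infty$, the pair $(Y,\mathcal LY)$ is an $L^p$ limit of pairs $(P,\mathcal LP)$ with $P\in\mathcal P$. This is an algebra.

Consider real smooth functions $f(x,v)$ supported in a region $|x|\le C(1+|v|)$, with $f$ and $\partial_xf$ bounded. Put $A(f)=\sum_if(x_i,v_i)$. Its $L^p$ norm is controlled by the $L^1$ and $L^p$ norms of $f$ for the intensity measure. Polynomials are dense in Gaussian $L^p$ spaces, so $A(f)\in\bar{\mathcal P}$. Since $A(f)$ has all exponential moments, also $e^{iA(f)}\in\bar{\mathcal P}$.

Fix a smooth function $\vartheta$ that equals 1 on $(-\infty,0]$ and 0 on $[1,\infty)$. Define the ranks

$$r_i=\sum_j\big(1_{\{j<i\}}-\vartheta(x_j)\big).$$

They satisfy $r_{i+1}=r_i+1$ and $r_i(t)=r_i-\sum_j[\vartheta(x_j+v_jt)-\vartheta(x_j)]$. For $g\in C_c^\infty(\mathbb R)$, let

$$Y=\sum_i1_{\{m_i=m\}}\,g(r_i+A(f)).$$

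The functions $Y$ and $e^{iA(f)}$ are bounded, they determine the labelled configuration, and their class is invariant under the flow. They thus generate a dense invariant subspace of the domain of $\mathcal L$, and such a subspace is a core. It remains to show that $Y\in\bar{\mathcal P}$.

Insert a smooth cutoff $w(x_i/L)$ in the definition of $Y$. This changes $Y$ and $\mathcal LY$ only on an event whose probability tends to zero as $L\to\infty$, and both stay bounded in every $L^p$. By Fourier inversion of $g$, it is then enough to treat $\sum_i1_{\{m_i=m\}}w(x_i/L)e^{iur_i}$, whose graph norms grow at most linearly in $u$. We have

$$e^{iur_i}=e^{-iu\vartheta(x_i)}\prod_{j<i}(1+\alpha(x_j))\prod_{j>i}(1+\alpha'(x_j)),$$

with $\alpha=e^{iu(1-\vartheta)}-1$ and $\alpha'=e^{-iu\vartheta}-1$. Since $x_i$ is confined by the cutoff, $\alpha$ and $\alpha'$ may be replaced by compactly supported functions. Expanding the products gives a series of observables of type $O$. It converges with its derivative in every $L^p$, because the number of particles in an interval has all exponential moments. ∎

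We quantize the generators and their derivatives as follows, with $\phi=(\varepsilon')^n$:

$$\hat A=v_\beta^{-n}\hat N(f;\nu^\phi),\qquad\widehat{\mathcal LA}=v_\beta^{-n-1}\hat N(f';\mathsf j^\phi),$$

$$\hat O=\hat N(F;\nu_{\mu_1},\dots,\nu_{\mu_n}),\qquad\widehat{\mathcal LO}=v_\beta^{-1}\sum_l\hat N(\partial_lF;\nu_{\mu_1},\dots,\mathsf j_{\mu_l},\dots,\nu_{\mu_n}).$$

For a polynomial $P$ in the generators, with its factors in a fixed order, we define $\hat P$ by substitution and $\widehat{\mathcal LP}$ by the Leibniz rule. By Proposition 3.12, the inner products of the vectors $\hat P\Omega_\beta$ and $\widehat{\mathcal LP}\Omega_\beta$ converge to those of $P$ and $\mathcal LP$ in $L^2$. Write $Y(t)=\tau_{tt_\beta}(Y)$.

**Proposition 3.15.** *For every polynomial $P$, uniformly for bounded $t$,*

$$\Big\|\Big(\hat P(t)-\hat P-\int_0^t\widehat{\mathcal LP}(u)\,du\Big)\Omega_\beta\Big\|\longrightarrow0 .\tag{3.15}$$

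*Proof.* We first treat the generators, in the norm $\|\cdot\|_*$. Denote by $O_*(\rho^2)$ any operator whose norm $\|\cdot\|_*$ is $\lessapprox\rho^2$. Its integral over a time of order $t_\beta$ tends to zero.

By (3.8) and summation by parts,

$$\delta(\hat A)=t_\beta^{-1}\widehat{\mathcal LA}+v_\beta^{-n}\sum_xf(\rho x)e_x^\phi+O_*(\rho^2).$$

The second statement of Proposition 3.13 disposes of the middle term.

For $O$ we use the normal-ordered operator

$$O'=\sum_{x_1<\dots<x_n}F(\rho x_1,\dots,\rho x_n)\;a^*_{\mu_1,x_1}\cdots a^*_{\mu_n,x_n}\,a_{\mu_n,x_n}\cdots a_{\mu_1,x_1}.$$

Call a gap $x_{l+1}-x_l$ *short* if it is at most $R$. We count powers by two rules. The number of configurations with $k$ short gaps is $\lessapprox\rho^{k-n}$. A monomial that ends in annihilators of total order $n'$ has norm $\|\cdot\|_*\lessapprox\rho^{n'}$. In particular, $\|O'-\hat O\|_*\lessapprox\rho$.

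We claim that $\delta(O')$ equals $t_\beta^{-1}\widehat{\mathcal LO}+O_*(\rho^2)$, plus finitely many terms $\sum_xX_xe_x$ as in Proposition 3.13. Apply (3.6) to the two operators at $x_l$.

The terms containing $\varepsilon_y$ form a discrete gradient in $x_l$, as in (3.8). Sum by parts. The bulk term is the $l$-th term of $t_\beta^{-1}\widehat{\mathcal LO}$, up to $O_*(\rho^2)$. In the boundary terms $x_l$ is pinned to a neighbor. The configurations with another short gap give $O_*(\rho^2)$. The others factor, up to $O_*(\rho^2)$, into spectators and a collision operator of the form $\sum a^*a^*aa$.

The terms containing $r$ or $r^*$ fall into four classes.

- With no short gap, they are of the form $\sum_xX_xe_x$, with $e$ as in (3.8).
- With two or more short gaps, they are $O_*(\rho^2)$.
- With one short gap, not adjacent to $x_l$, the factor $e_{x_l}$ raises the total order to $n+1$. These terms are $O_*(\rho^2)$.
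- With one short gap adjacent to $x_l$, say between $x$ and $y$, the close pair contributes $r_x^*\nu_ya_x$, $a_x^*\nu_yr_x$ or $a_x^*e_ya_x$.

In the last class we may discard operators that end in annihilators of order three. By (3.7), the three expressions then reduce to

$$[r_x^*,a_y^*]\,a_ya_x,\qquad\sum_ja_x^*[\nu_y,b_{j,x}^*]\,d_{j,x},\qquad0 .$$

These are collision operators that decrease rapidly in $y-x$. Replacing $y$ by $x$ in $F$ and in the constraints on the other sites costs $O_*(\rho^2)$. Summing over $y$ then proves the claim.

By Proposition 3.13, the operator $Y$ in (3.15) satisfies $\|Y\|_*\to0$ when $P$ is a generator.

Now consider the operators $\hat P(t)$ and $\widehat{\mathcal LP}(t)$, their adjoints, and their images under $\tau_{\pm i\beta}$. Call *tame* any family obtained from these by sums, products and integration over bounded time intervals. By (2.5) and Proposition 3.12, tame families have bounded expectations. Cutting off $|Y|$ at height $L$, we find

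$$\omega_\beta(Y^*Y)\le2L\|Y\|_*+L^{-2}\omega_\beta\big((Y^*Y)^2\big).$$

This proves (3.15) for generators.

Call a tame family $Y$ *null* if $\|Y\Omega_\beta\|\to0$. Null families form a two-sided ideal, because the KMS condition gives

$$\|ZYZ'\Omega_\beta\|^2=\omega_\beta\big(\tau_{-i\beta}(Z')Z'^*Y^*Z^*ZY\big)\le C\|Y\Omega_\beta\| .\tag{3.16}$$

In a product of generators we may therefore replace each $\hat P(t)$ by $\hat P+\int_0^t\widehat{\mathcal LP}(u)du$, apply the product rule, and undo the replacement. This gives (3.15) for all polynomials. ∎

We can now assemble the pieces.

*Proof of Theorem 3.2.* We first identify the magnetization. Write $\Sigma=\Sigma_0(f)\in\mathcal P$. We claim that for every polynomial $P$,

$$\|(S_0(f)-\hat\Sigma)\hat P\Omega_\beta\|\to0 .\tag{3.17}$$

Let $\bar s$ be a filter of $s$ by a function of $E$ that is supported in $[-\kappa,\kappa]$ and equals 1 at 0. Then $\bar s\Omega=0$ and $\sum_x\bar s_x=Q$, so $\bar s$ is a density with symbol $\sigma_m$. By Proposition 3.12, (3.17) holds with $\hat N(f;\bar s)$ in place of $S_0(f)$.

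Since $\delta(s)$ is a discrete gradient, $s-\bar s=w-w_1$ for some $w\in\mathcal A_\infty$ with $\omega(w)=0$. Thus

$$Y=S_0(f)-\hat N(f;\bar s)=\sum_x\big(f(\rho x)-f(\rho x-\rho)\big)w_x$$

is bounded in norm. For every $L$,

$$\|Y\Omega_\beta\|\le C\Big\|\frac1L\sum_{x=1}^Lw_x\Omega_\beta\Big\|+CL\rho .$$

Let $\beta\to\infty$ and then $L\to\infty$. By Corollary 3.10, $\|Y\Omega_\beta\|\to0$. The identity in (3.16), with $Z=1$, now gives (3.17).

By Lemma 3.14 we can choose countably many generators that generate a core and include those needed for the $\Sigma_0(f_j)$. We then need only countably many of the limit relations above, and each holds for all small $\kappa$. By a diagonal argument, they all hold if $\kappa$ tends to zero slowly enough as $\beta\to\infty$. From now on, polynomials are in these generators.

Say that vectors $\Psi_\beta$ *converge* to $Y\in L^2$ if $\|\Psi_\beta-\hat P\Omega_\beta\|\to\|Y-P\|_{L^2}$ for all $P$. Inner products of convergent families converge. Say that unitaries $V_\beta$ converge to a unitary $V$ if $V_\beta\hat P\Omega_\beta$ converges to $VP$ for all $P$. By density, they then map any family that converges to $Y$ to one that converges to $VY$.

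Let $U_\beta(t)$ implement $\tau_{tt_\beta}$ and fix $\Omega_\beta$. We show that it converges to $U(t)$, by the argument of Trotter and Kurtz [Ku]. Fix $P$ and $\zeta>0$. By the core property there is a piecewise linear path of polynomials $P_u$ with $P_0=P$ and

$$\Big|\int_0^t\|\mathcal LP_u-\partial_uP_u\|_{L^2}\,du\Big|\le\zeta .$$

Then $\|U(t)P-P_t\|_{L^2}\le\zeta$. By (3.15),

$$U_\beta(t)\hat P\Omega_\beta-\hat P_t\Omega_\beta=\int_0^tU_\beta(t-u)\big(\widehat{\mathcal LP_u}-\partial_u\hat P_u\big)\Omega_\beta\,du+o(1),$$

which has norm at most $\zeta+o(1)$. This proves the convergence.

Similarly, Duhamel's formula and (3.17) give

$$\limsup_{\beta\to\infty}\Big\|\Big(e^{iS_0(f)}-\sum_{k<n}\frac{(i\hat\Sigma)^k}{k!}\Big)\hat P\Omega_\beta\Big\|\le\frac{\|\Sigma^nP\|_{L^2}}{n!}.$$

The right side tends to zero with $n$, since $\Sigma$ has all exponential moments. So $e^{iS_0(f)}$ converges to multiplication by $e^{i\Sigma}$.

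Composing these unitaries gives (3.2). By (3.17) with $P=1$, the vector $S_t(f)\Omega_\beta$ converges to $\Sigma_t(f)$, which gives (3.3). ∎

### 3.5 Weakly coupled chains

*Proof of Theorem 3.3.* We use two results of Yarotsky, valid for small $\lambda$. In every finite volume the ground state is simple, and the excitation energies lie in $\bigcup_{n\ge1}[n(1-C\lambda),n(1+C\lambda)]$ [Ya1]. In infinite volume the ground state is unique [Ya2]. In particular, H1 holds.

*Reduction to a fixed particle number.* We use the spectral flow [BMNS]. Let $\varphi_0$ be an even bump function supported in $(-\frac12,\frac12)$, with $\varphi_0(0)=1$. The flow is generated by the filter of $\sum_xh'_x$ with the function $i(1-\varphi_0(E))/E$. The $\lambda$-derivative of the conjugated Hamiltonian is then the conjugate of $\sum_x\varphi_0\cdot h_x'$. This commutes with the spectral projections for the clusters near 0, 1 and 2. These projections are therefore constant, and equal those of $\mathsf N=\sum_x\mathsf n_x$.

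In infinite volume the flow consists of automorphisms of $\mathcal A_\infty$ that commute with the symmetries and depend smoothly on $\lambda$ [BMNS, KS]. We may thus assume that $\Omega$ is the product of the vectors $|0\rangle$, and that

$$h=\mathsf n+\lambda h''(\lambda).$$

Here $h''$ is a $C^1$ function with values in $\mathcal A_\infty$, and $h''(0)$ is the part of $h'$ that conserves $\mathsf N$. The subspaces $\mathsf N=1$ and $\mathsf N=2$ are invariant, and $H\ge5/2$ on $\mathsf N\ge3$.

On $\mathsf N=1$, Schur's lemma shows that $H$ is a scalar multiplier $\varepsilon=1+\lambda\varepsilon_1(k)$. As $\lambda\to0$, $\varepsilon_1$ converges in $C^\infty$ to $\text{const}+2\operatorname{Re}(\mathsf te^{-ik})$. This gives H2.

*The two-particle problem.* Let $\sigma^+$ denote any of the one-site operators $|m\rangle\langle0|$. Then

$$H\sigma_x^+\sigma_y^+\Omega=\sigma_y^+H\sigma_x^+\Omega+\sigma_x^+H\sigma_y^+\Omega+[[H,\sigma_x^+],\sigma_y^+]\Omega ,$$

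and the last term decreases rapidly in $y-x$. Fix the total momentum $2k_0+\varkappa$, and use the relative coordinate $z=y-x\ge1$. On $\mathsf N=2$, the operator $(H-2\Delta)/\lambda$ becomes an operator $\mathsf h_\varkappa$ on $\ell^2(\mathbb N;\mathbb C^M\otimes\mathbb C^M)$. It is the sum of two terms. The first is the compression to $z\ge1$ of the multiplier

$$\varepsilon_1(k_0+\varkappa/2+q)+\varepsilon_1(k_0+\varkappa/2-q)-2\varepsilon_1(k_0)\ \ge\ c(\varkappa^2+|q|^2),$$

where $\varkappa$ is small. The second, $V_\varkappa$, has a kernel that decreases rapidly in both variables and depends continuously on $\varkappa$. At $\lambda=0$ it is $\mathsf V1_{\{z=1\}}$.

Let $\dot H$ be the Hilbert space of sequences with $u(0)=0$ and norm $\|\nabla u\|$. Finitely supported sequences are dense in it. Since $|u(z)|\le\sqrt z\|\nabla u\|$, the operator $\mathsf h_0$ defines a bounded form on $\dot H$, of class $C^1$ in $\lambda$. At $\lambda=0$ this form is

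$$2|\mathsf t|\,\|\nabla u\|^2+\langle u(1),\mathsf Vu(1)\rangle .$$

As $u(1)$ is the first component of $\nabla u$, the form is invertible in case 1. Hence $\mathsf h_0:\dot H\to\dot H^*$ is an isomorphism for small $\lambda$.

For the ladder, $\mathsf t=\frac12$, and $\mathsf V$ equals $\frac12,-\frac12,-1$ in total spin $2,1,0$. So at $\lambda=0$ the form has one isolated zero mode $u_0$, the constant singlet sequence, and we need the next order.

The part of $\sum_xh'_x$ that raises $\mathsf N$ is $B^+=\frac12\sum_x\sum_{m=1}^3|mm\rangle\langle00|_{x,x+1}$, in the Cartesian basis of the triplet. Let $B^-$ be its adjoint. The term of order $\lambda^2$ in the conjugated Hamiltonian is $\frac12[B^+,B^-]$. Up to a constant and a multiple of $\mathsf N$, it consists of three parts:

- hopping by two sites over an empty site, with amplitude $-\frac18$;
- hopping of an adjacent singlet pair by one site, with amplitude $\frac38$;
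- a nearest-neighbor potential that vanishes on singlets.

In the singlet channel, with $u(z)=0$ for $z\le0$, the form $\mathsf h_0$ is therefore

$$\|\nabla u\|^2-|u(1)|^2+\lambda\Big(\frac14\sum_{z\ge-1}|u(z+2)-u(z)|^2+\frac34|u(1)|^2\Big)+o(\lambda)\|\nabla u\|^2 .$$

Its value on $u_0$ is $\frac54\lambda+o(\lambda)$. By first-order perturbation theory, $\mathsf h_0$ is again an isomorphism for small $\lambda>0$.

*Verification of H3.* Fix such a $\lambda$. Given $w\in\dot H^*$ and $\zeta>0$, choose a finitely supported $w'$ with $\|w-\mathsf h_0w'\|_{\dot H^*}\le\zeta$. As $\varkappa\to0$, $(\mathsf h_\varkappa-\mathsf h_0)w'\to0$ in $\dot H^*$. Hence, for small $\varkappa$ and all $u\in\ell^2$,

$$|\langle w,u\rangle|\le2\zeta\|\nabla u\|+C_\zeta\|\mathsf h_\varkappa u\| .\tag{3.18}$$

Apply this to finitely many coordinates $u(z)$, and use the decay of $V_\varkappa$ for the others. For any $\zeta>0$ we obtain $|\langle u,V_\varkappa u\rangle|\le\zeta\|\nabla u\|^2+C_\zeta\|\mathsf h_\varkappa u\|^2$ when $\varkappa$ is small. Therefore

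$$c\big(\|\nabla u\|^2+\varkappa^2\|u\|^2\big)\le\langle u,\mathsf h_\varkappa u\rangle+C\|\mathsf h_\varkappa u\|^2 .$$

It follows that $\mathsf h_\varkappa$ has no spectrum in $(-1/C,0)$. It also follows that a unit vector with spectral support in $[0,\eta]$ satisfies $\|\nabla u\|^2+\varkappa^2\le C\eta$.

For $B\in\mathcal A_\infty$, the two-particle component $w_\varkappa$ of $B\Omega$ is a rapidly decreasing sequence, continuous in $\varkappa$. By (3.18) with $w=w_0$, its projection onto $0\le\mathsf h_\varkappa\le\eta$ has norm $o(\sqrt\eta)$, uniformly in $\varkappa$. This projection vanishes unless $|\varkappa|\le C\sqrt\eta$. Integrating its square over $\varkappa$ gives (3.1). ∎
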